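\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tcl}{\operatorname{tcl}}
\newcommand{\slope}{\operatorname{slope}}
\newcommand{\Hex}{\operatorname{Hex}}
\newcommand{\Arc}{\operatorname{Arc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sq}{\textsc{Square}_n}
\newcommand{\Cube}{d\text{-}\textsc{Cube}_n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp Asymptotics for Sandpile Transience on the Grid}
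\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The transience class of an Abelian sandpile is the largest number of grains that
an adversary can add to the empty configuration without making it recurrent. For
the $n\times n$ grid it was known to lie between $\Omega(n^4)$ and
$O(n^4\log^4 n)$, and it was conjectured to be $O(n^4)$. We disprove the
conjecture and show that the transience class equals
\[
 \frac{256\pi^3}{\Gamma(1/4)^8\log\lambda}\,n^4\log n+O(n^4\log\log n),
\]
where $\lambda$ is the real root of $(\lambda-1)^2(4\lambda-3)=4$. The number
$\lambda$ is the ratio of self-similarity at a corner of the scaling limit of the
sandpile identity, which we construct explicitly. In each dimension $d\ge3$ there
is no logarithm: the transience class is asymptotic to a constant times $n^{3d-2}$.
\end{abstract}

\section{Introduction}

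Bak, Tang, and Wiesenfeld~\cite{BTW} proposed sandpiles as an example of
\emph{self-organized criticality}, in which a slowly driven system moves to a
critical state with no parameter being tuned. In Dhar's \emph{Abelian sandpile
model}~\cite{Dhar}, grains are dropped one by one on a graph with a sink. A vertex
with at least as many grains as its degree \emph{topples}, passing a grain along
each of its edges, and grains that reach the sink are lost. The stable
configurations that can occur again and again are called \emph{recurrent}, and they
make up the steady state. The others are \emph{transient}. The \emph{transience
class} measures how long an adversary who places the grains can keep the system
transient.

Babai and Gorodezky~\cite{BG} proved that the transience class of the $n\times n$
grid is $O(n^{30})$. Choure and Vishwanathan~\cite{CV} connected the problem with
electrical potentials. They obtained a constant-factor approximation for graphs of
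bounded degree, proved the bounds $\Omega(n^3)$ and $O(n^7)$ for the grid, and
conjectured $O(n^4)$. The best bounds we know of are those of Durfee, Fahrbach,
Gao, and Xiao~\cite{DFGX}: $\Omega(n^4)$ and $O(n^4\log^4n)$ in the plane, and
$\Omega(n^{3d-2})$ and $O(n^{3d-2}\log^{d+2}n)$ in dimension $d$. This leaves the
following question.

\begin{question}
What is the asymptotic value of the transience class of the grid?
\end{question}

\subsection{Results}

Logarithms are natural. Let $\theta=0.58315\ldots$ be the positive root of
$\theta(1+\theta)(1+2\theta)=2$, and put
\[
 \lambda=1+\theta+\theta^2=1.92322\ldots,\qquad \kappa=1/\log\lambda .
\]
Then $\lambda$ is the unique real root of $(\lambda-1)^2(4\lambda-3)=4$.

\begin{theorem}\label{thm:main}
The transience class of the $n\times n$ grid is
\[
 \tcl(\Sq)=\frac{256\pi^3}{\Gamma(1/4)^8\log\lambda}\,n^4\log n+O(n^4\log\log n).
\]
\end{theorem}

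\noindent
The leading constant is about $0.4065$. In particular, the $O(n^4)$ conjecture is
false. The extra logarithm occurs only in the plane.

\begin{theorem}\label{thm:high}
For each $d\ge3$ there is a constant $c_d\in(0,\infty)$ such that the
$d$-dimensional grid of side $n$ satisfies $\tcl(\Cube)=(c_d+o(1))\,n^{3d-2}$.
\end{theorem}

\noindent
In both theorems, dropping every grain on one corner is asymptotically optimal. We
characterize $c_d$ by a sequence of integer programs, but have no closed form for
it. We also do not know whether the error term in Theorem~\ref{thm:main} is sharp.

The planar constant comes from the identity element of the sandpile group, about
which we prove the following.

\begin{theorem}\label{thm:identity}
Let $m=n+1$, and let $f_m$ be the function on $\{0,\dots,m\}^2$ that vanishes on
the boundary and whose Laplacian is the identity configuration of $\Sq$. There are
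$\nu>0$ and an explicit function $\Phi$ on $[0,2]^2$, constructed in
Section~\ref{sec:construction}, such that
\[
 \max_x\big|f_m(x)-(m/2)^2\,\Phi(2x/m)\big|=O(m^{2-\nu}).
\]
The Hessian of $\Phi$ is the identity matrix on the central square
$(\theta,2-\theta)^2$.
\end{theorem}

\noindent
Sportiello~\cite{Spo} announced an explicit description of the limit shape of the
identity in 2015, and we claim no priority for the shape. Pegden and
Smart~\cite{PS20} found the limit, with a rate of convergence, for the analogous
problem in which the maximal stable height is $2$ instead of $3$. They note that
Sportiello's ansatz can be used for height $3$, but do not carry this out. Since
we need the statement with a rate, we give a full proof, which does not use the
ansatz. Kaiser~\cite{Kaiser} recently proved that for large even $n$ the identity
is exactly $2$ on a macroscopic central square. That microscopic statement does
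not follow from ours, and we do not use it.

\subsection{Techniques}

As in~\cite{CV,DFGX}, we compare the sandpile with an electrical network. After
$N$ grains are dropped on one corner, the potential near the opposite corner is
close to $Kx_1x_2$, where $K$ is an explicit multiple of $N/n^4$. The function
$x_1x_2$ is harmonic and integer-valued, so we may subtract integer multiples of
it without affecting stability. What remains is the integer program that defines
the sandpile identity. This reduces Theorem~\ref{thm:main} to showing that
$f_m(1,1)$ is about $-\kappa\log m$.

A linear relaxation cannot find $\kappa$, because integrality matters at every
scale. Instead we use the theorem of Levine, Pegden, and Smart~\cite{LPS17} that
describes the quadratic growth of integer superharmonic functions by an Apollonian
circle packing. We build the graph of $\nabla\Phi$ from triangles in $\C^2$ by two
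subdivision rules. The first is the Apollonian triangulation
of~\cite{LPS16,PS20}, written in other coordinates. The second crosses a straight
line of the packing, and it closes up because of the cubic equation for $\theta$.
To compare $f_m$ with $\Phi$ we follow Pegden and Smart, using their periodization
argument~\cite{PS13} and an Alexandroff--Bakelman--Pucci argument as
in~\cite{PS20}. Since the error is a power of $m$, we can descend from scale $m$
to the lattice scale in $O(\log\log m)$ steps.

\section{Preliminaries}\label{sec:prelim}

Throughout, $m=n+1$ is large and the constants $c,C>0$ depend only on $d$. We
write $|x|$ for the maximum norm and $\|x\|$ for the Euclidean norm. Let
\[
 B_R=\{1,\dots,R-1\}^d,\qquad \partial B_R=\{0,\dots,R\}^d\setminus B_R,\qquad
 H(x)=x_1\cdots x_d ,
\]
and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. Note that $\Delta H=0$. We use
$\partial X$ in the same way for any lattice box $X$.

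\subsection{Abelian Sandpile Model}

The graph $\Cube$, or $\Sq$ if $d=2$, has non-sink vertices $B_m$, and
$\partial B_m$ acts as its sink. If the grains $\eta\colon B_m\to\Z_{\ge0}$ are
added to the empty configuration, in any order, the result is the stable
configuration $\eta+\Delta u$. Here $u$ counts topplings and vanishes on
$\partial B_m$.

\begin{definition}
The \emph{transience class} $\tcl$ is the maximum of $\sum_x\eta(x)$ over all
$\eta$ whose stabilization is transient.
\end{definition}

\begin{fact}[Least action~\cite{FLP}]
The function $u$ is the least nonnegative integer function that vanishes on
$\partial B_m$ and satisfies $\eta+\Delta u\le2d-1$ on $B_m$.
\end{fact}

\begin{fact}[Burning criterion~\cite{Dhar,HLMPPW}]
A stable configuration $\sigma$ is transient if and only if it has a
\emph{forbidden set}: a nonempty $S\subseteq B_m$ with $\sigma(x)<\deg_S(x)$ for
all $x\in S$, where $\deg_S(x)$ counts the neighbors of $x$ in $S$.
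\end{fact}

Call an integer function $f$ \emph{$\eta$-admissible} on a box if
$\eta+\Delta f\le2d-1$ there, and \emph{admissible} if it is $0$-admissible.

\begin{lemma}\label{lem:transient}
The stabilization of $\eta$ is transient if and only if some $\eta$-admissible
function on $B_m$ vanishes on $\partial B_m$ and takes a negative value.
\end{lemma}

\begin{proof}
Let $\sigma=\eta+\Delta u$. If $S$ is forbidden for $\sigma$, then $u-\mathbf 1_S$
is $\eta$-admissible, and by least action it takes a negative value. Conversely,
given $f$ as in the statement, let $S\subseteq B_m$ be the set where $f-u$ attains
its negative minimum. On $S$ we have $\Delta(f-u)\ge2d-\deg_S$ and
$\sigma+\Delta(f-u)\le2d-1$, so $S$ is forbidden.
\end{proof}

We have two ways to produce admissible functions.
\begin{itemize}
\item \emph{Rounding.} If $h$ is real and $\Delta h\le-\eta$, then
$\Delta\lceil h\rceil<2d-\eta$, so $\lceil h\rceil$ is $\eta$-admissible.
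\item \emph{Gluing.} The minimum of two $\eta$-admissible functions is
$\eta$-admissible. So if $f$ is $\eta$-admissible on $B_m$, and $g$ is
$\eta$-admissible on a box $X\subseteq B_m$ with $g\ge f$ on $\partial X$, then
replacing $f$ by $\min\{f,g\}$ on $X$ keeps it $\eta$-admissible.
\end{itemize}
Admissible functions on a box with given integer boundary values exist by
rounding, and they are bounded below by the maximum principle. Hence there is a
least one. It lies below every admissible function with larger boundary values.
By gluing, its restriction to a smaller box is again least for its own boundary
values.

Let $f_R$ be the least admissible function on $B_R$ with boundary values $0$. By
minimality, $\Delta f_R$ is nonnegative and has no forbidden set, since otherwise
we could lower $f_R$ at a vertex or on that set. Thus $\Delta f_R$ is the
recurrent configuration equivalent to $0$, that is, the identity. For $K\in\Z$ the
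least admissible function with boundary values $KH$ is $KH+f_R$. Consequently,
\begin{align}
 f\text{ admissible on }B_R\text{ and }f\ge KH\text{ on }\partial B_R
   &\ \Longrightarrow\ f\ge KH+f_R\text{ on }B_R,\label{eq:above}\\
 R\le m\text{ and }f_m\le KH\text{ on }\partial B_R
   &\ \Longrightarrow\ f_m\le KH+f_R\text{ on }B_R.\label{eq:below}
\end{align}

\subsection{Electrical Networks}

Let $G=(-\Delta)^{-1}$ on $B_m$ with zero boundary values. So $G(x,y)=G(y,x)$ is
the potential at $x$ when a unit current enters at $y$. Let $E(x)=\sum_yG(x,y)$
and $v=(n,\dots,n)$. If $f$ is $\eta$-admissible and vanishes on $\partial B_m$,
and $N=\sum_x\eta(x)$, then
\begin{equation}\label{eq:linear}
 f(x)\ge N\min_{y\in B_m}G(y,x)-(2d-1)E(x).
\end{equation}
In particular, $-(2d-1)E\le f_m\le0$. The next lemma sharpens the potential
estimates of~\cite{DFGX}. Its proof, which like theirs separates the coordinates,
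is in Appendix~\ref{app}.

\begin{lemma}\label{lem:green}
There is a constant $\gamma_d>0$ such that the following hold for all $x,w\in B_m$.
\begin{enumerate}
\item[(a)] If $|w|\le\eps m$ and $\eps\le1/2$, then
\[
 G(x,w)\ge(\gamma_d-C\sqrt\eps)\frac{H(w)}{m^{3d-2}}\qquad\text{and}\qquad
 G(v,w)\le(\gamma_d+C\sqrt\eps)\frac{H(w)}{m^{3d-2}}.
\]
\item[(b)] If $|w|\le m/2$, then $G(x,w)\ge cH(w)/m^{3d-2}$.
\item[(c)] If $d=2$, then $E(x)\le CH(x)\log(2m/|x|)$. If $d\ge3$, then
$E(x)\le CH(x)\log(2|x|)/|x|$.
\item[(d)] We have $\gamma_2=\Gamma(1/4)^8/(256\pi^3)$.
\end{enumerate}
\end{lemma}

\subsection{Integer Superharmonic Matrices}

A symmetric $2\times2$ matrix $A$ is \emph{attainable} if some $g\colon\Z^2\to\Z$
satisfies $\Delta g\le3$ and $g(x)=\frac12x^TAx+o(\|x\|^2)$. It is \emph{critical}
if it is attainable but $A+\eps I$ is not attainable for any $\eps>0$.

For $k\in\Z$, take the lines $\Im\tau=k$ and $\Im\tau=k+1$ and the circle of
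radius $\frac12$ centered at $(k+\frac12)i$. Close this family under adding the
circles tangent to three mutually tangent members. Let $\mathcal B$ be the set of
bounded discs enclosed by the resulting circles, for all $k$. These discs have
disjoint interiors, and they include the Ford discs on both sides of the real
axis. For a disc $D$ with center $\tau$ and radius $\rho$, put
\[
 M(D)=\begin{pmatrix}\rho+\Im\tau&\Re\tau\\ \Re\tau&\rho-\Im\tau\end{pmatrix}.
\]
In the semidefinite order, $M(D)\le M(D')$ if and only if $D\subseteq D'$.

\begin{theorem}[{\cite[Theorem 1.1]{LPS17}}]\label{thm:LPS}
A matrix $A$ is attainable if and only if $\tr A\le2$ or $A\le I+M(D)$ for some
$D\in\mathcal B$.
\end{theorem}

\noindent
The statement in~\cite{LPS17} uses the bound $\Delta g\le1$, and describes a
circle by its center $(2\Im\tau,2\Re\tau)$ and radius $2\rho$. Adding
$\frac12x_1(x_1+1)+\frac12x_2(x_2+1)$ converts it to the form above. No disc of
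$\mathcal B$ contains a neighborhood of another one, or a neighborhood of $0$.
Hence \emph{the matrices $I$ and $I+M(D)$, for $D\in\mathcal B$, are critical}.
This is all that we need from Theorem~\ref{thm:LPS}.

\section{Upper Bounding the Transience Class}\label{sec:upper}

Until Section~\ref{sec:high} we take $d=2$ and $\gamma=\gamma_2$. Both halves of
Theorem~\ref{thm:main} rest on one estimate for the identity, which we prove in
Section~\ref{sec:corner}. Define
\[
 a_m=-f_m(1,1),\qquad b_m=\max_{x\in B_m}\frac{-f_m(x)}{H(x)}.
\]

\begin{lemma}\label{lem:corner}
Both $a_m$ and $b_m$ equal $\kappa\log m+O(\log\log m)$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Suppose that $\eta$ has $N$ grains and a transient stabilization. Take $f$ from
Lemma~\ref{lem:transient}, with $f(w)<0$. By symmetry we may assume $|w|\le m/2$.
Let $R=\lfloor m/\log^2m\rfloor$.

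If $|w|\ge R$, then \eqref{eq:linear} and Lemma~\ref{lem:green}(b,c) give
$0>cN/m^4-C\log\log m$, which is more than we need. Otherwise $w\in B_R$. By
\eqref{eq:linear} and Lemma~\ref{lem:green}(a,c), we have $f\ge KH$ on
$\partial B_R$, where
\[
 K=\Big\lfloor\Big(\gamma-\frac{C}{\log m}\Big)\frac N{m^4}-C\log\log m\Big\rfloor .
\]
Now \eqref{eq:above} gives $0>f(w)\ge(K-b_R)H(w)$. Hence
$K<b_R=\kappa\log m+O(\log\log m)$, and so
$N\le(\kappa/\gamma)m^4\log m+O(m^4\log\log m)$. By Lemma~\ref{lem:green}(d),
$\kappa/\gamma$ is the constant in the theorem.
\end{proof}

\section{Lower Bounding the Transience Class}\label{sec:lower}

For the lower bound we drop all the grains on $v$, round their potential, and glue
in the identity at the opposite corner.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Keep $R=\lfloor m/\log^2m\rfloor$, and let
\[
 K=a_R-1,\qquad N=\Big\lfloor\frac{Km^4}{\gamma+C/\log m}\Big\rfloor,\qquad
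 \eta=N\mathbf 1_{\{v\}},
\]
with $C$ as in Lemma~\ref{lem:green}(a). The function $f=\lceil NG(v,\cdot)\rceil$
is $\eta$-admissible and vanishes on $\partial B_m$. Since $KH$ is integer-valued,
Lemma~\ref{lem:green}(a) gives $f\le KH$ on $\partial B_R$. As $v\notin B_R$, we
may glue in $KH+f_R$ on $B_R$. The new function is at most $K-a_R=-1$ at $(1,1)$,
so Lemma~\ref{lem:transient} gives $\tcl(\Sq)\ge N$. By Lemma~\ref{lem:corner},
$N=(\kappa/\gamma)m^4\log m+O(m^4\log\log m)$.
\end{proof}

\section{The Identity Near a Corner}\label{sec:corner}

This section proves Theorem~\ref{thm:identity} and Lemma~\ref{lem:corner}. We use
the following properties of $\Phi$, which are established in
Section~\ref{sec:construction}.

\begin{proposition}\label{prop:Phi}
There is a Lipschitz function $\Phi$ on $[0,2]^2$ that vanishes on the boundary
and has the following properties.
\begin{enumerate}
\item[(a)] Away from the corners $\nabla\Phi$ is locally Lipschitz. At distance
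$s$ from the nearest corner, $\|D^2\Phi\|\le C\log(4/s)$ almost everywhere.
\item[(b)] There is $c_0>0$ such that for each $\delta\in(0,1)$, all $y$ outside a
set of area $C\delta^{c_0}$ have this property: the square $y+[-\delta,\delta]^2$
lies in $[0,2]^2$, and on it $\Phi$ is a quadratic polynomial with a critical
Hessian.
\item[(c)] For $y\in[0,\frac12]^2$ we have
$\Phi(y/\lambda)=\lambda^{-2}(\Phi(y)-y_1y_2)$.
\item[(d)] On $(\theta,2-\theta)^2$ we have $D^2\Phi=I$.
\end{enumerate}
\end{proposition}

\subsection{Comparing with Quadratics}

We first turn the two halves of criticality into statements about a finite box.
Let $X=\{x\in\Z^2:|x-z|<r\}$, where $z\in\Z^2$ and $r$ is a large integer. Let $q$
be a quadratic polynomial with Hessian $A$.

\begin{lemma}\label{lem:approx}
If $A$ is critical, then some admissible $g$ on $X$ satisfies $|g-q|\le Cr^{3/2}$
on $X\cup\partial X$. The constant does not depend on $q$.
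\end{lemma}

\begin{proof}
Let $L=\lceil\sqrt r\rceil$. Choose a symmetric $A'$ with entries in $L^{-1}\Z$
such that $A-A'$ is positive definite and has norm $O(1/L)$. Criticality gives
$\tr A\ge2$, so $\tr A'\ge0$. Put $q'(x)=\frac12x^TA'x$. Since $A$ is attainable,
some admissible function on $\Z^2$ lies above $q'$. Let $g$ be the least one.

For $y\in2L\Z^2$, the function $q'(\cdot+y)-q'$ is affine and integer-valued. So
by minimality $h=g-q'$ is $2L$-periodic, and we view it on the torus, where
$\Delta h\le3$. Suppose $x\sim x'$ and $h(x)<h(x')$. Summing $\Delta h$ over the
set $\{h\le h(x)\}$ gives the total increase of $h$ along the edges leaving that
set. Hence $h(x')-h(x)\le12L^2$, and $h$ has oscillation $O(L^3)$.

On $X\cup\partial X$, the function $q-q'$ is within $O(r^2/L)$ of an affine
function, which is within $O(r)$ of an integer-valued affine function. Adding the
latter and a suitable integer to $g$ leaves an error
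$O(L^3+r^2/L+r)=O(r^{3/2})$.
\end{proof}

\begin{lemma}[Periodization, after~\cite{PS13}]\label{lem:periodize}
Suppose that $f$ is admissible on $X$, that $f(z)=q(z)$, and that $f-q>r+1$ on
$\partial X$. Then $A$ is attainable.
\end{lemma}

\begin{proof}
For $y\in\Z^2$, the function $x\mapsto q(x)-q(x-y)$ is affine. Round its slope and
its value at $z+y$ to obtain an integer-valued affine function $\ell_y$. On
$y+(X\cup\partial X)$ define $g_y(x)=f(x-y)+\ell_y(x)$. Then $(g_y-q)(x)$ is within
$r+\frac12$ of $(f-q)(x-y)$, and it is at most $\frac12$ at $x=z+y$.

Let $g(x)$ be the minimum of $g_y(x)$ over all $y$ for which it is defined. Then
$g-q$ is bounded and at most $\frac12$. Since $g_y-q>\frac12$ on $y+\partial X$, a
minimizing $y$ has $x\in y+X$. Therefore $\Delta g(x)\le\Delta g_y(x)\le3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:identity}}

\begin{proof}
Put $\varphi(x)=(m/2)^2\Phi(2x/m)$, $\nu=\min\{c_0,1\}/5$, $\eps=m^{-\nu}$, and
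$r=\lfloor\sqrt m\rfloor$. Fix a sign and let
\[
 W(x)=\pm(f_m-\varphi)(x)+\eps\|x\|^2 .
\]
It suffices to show that $\max W<5\eps m^2$, so suppose not. On $\partial B_m$ we
have $W\le2\eps m^2$. Hence for each $p\in[0,\eps m]^2$, the function
$W(x)-p\cdot x$ attains its maximum at a point $z\in B_m$. We call $z$ a
\emph{contact point}. For the coordinate vectors $e_j$ we have
\[
 W(z+e_j)-W(z)\le p_j\le W(z)-W(z-e_j).
\]
So the vectors $p$ that lead to a given $z$ lie in a rectangle whose two side
lengths add up to $-\Delta W(z)$. This is $O(\log m)$, by
Proposition~\ref{prop:Phi}(a) and $0\le\Delta f_m\le3$. Thus there are at least
$c\eps^2m^2/\log^2m$ contact points.

Call $z\in B_m$ \emph{good} if $z+[-r,r]^2\subseteq[0,m]^2$ and $\varphi$ is a
quadratic with a critical Hessian on this square. If $z$ is not good, then all $y$
with $|y-2z/m|<1/m$ are exceptional in Proposition~\ref{prop:Phi}(b) with
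$\delta=3r/m$. So only $O(m^{2-c_0/2})$ points are not good, and some contact
point $z$ is good. For this $z$ and the corresponding box $X$, there is a
quadratic $q$ with a critical Hessian $A$ such that
\[
 q(z)=f_m(z),\qquad \pm(f_m-q)(x)\le-\eps\|x-z\|^2\quad\text{on }X\cup\partial X .
\]
Note that $\eps r^2/r^{3/2}\to\infty$.

For the plus sign, take $g$ from Lemma~\ref{lem:approx}. Then
$g-\lceil\eps r^2/2\rceil$ is admissible, lies above $f_m$ on $\partial X$, and
lies strictly below $f_m$ at $z$. This contradicts the minimality of $f_m$. For
the minus sign, apply Lemma~\ref{lem:periodize} to $f_m$ and
$q+\frac\eps2\|x-z\|^2$. It shows that $A+\eps I$ is attainable, which is again a
contradiction. The last assertion of the theorem is Proposition~\ref{prop:Phi}(d).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:corner}}

We first convert the uniform error of Theorem~\ref{thm:identity} into an error
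that vanishes on the axes.

\begin{lemma}\label{lem:outer}
If $x\in B_m$ and $|x|\ge m^{1-\nu/2}$, then
$\big|f_m(x)+\kappa H(x)\log(m/|x|)\big|\le CH(x)$.
\end{lemma}

\begin{proof}
For $|x|\ge m/8$ this follows from $-3E\le f_m\le0$ and Lemma~\ref{lem:green}(c).
So let $R=|x|<m/8$, and assume by symmetry that $x_2=R$.

Since $\Phi$ is Lipschitz and vanishes on the axes, $\Phi(y)=O(y_1y_2)$ for
$\frac1{2\lambda}\le|y|\le\frac12$. Iterating Proposition~\ref{prop:Phi}(c) gives
$\Phi(\lambda^{-j}y)=\lambda^{-2j}(\Phi(y)-jy_1y_2)$. Therefore
\[
 \Phi(y)=y_1y_2\big(\kappa\log|y|+O(1)\big)\qquad\text{for }y\in(0,\tfrac12]^2 .
\]
Let $g=f_m+\kappa\log(m/R)H$. Because $m^{2-\nu}\le R^2$,
Theorem~\ref{thm:identity} gives $|g|\le C_1R^2$ on $\{0,\dots,2R\}^2$, for some
constant $C_1\ge2$. Also $|\Delta g|\le3$, and $g$ vanishes on the axes. The
function
\[
 \psi(y)=C_1\big((y_2-R)^2+2y_1(3R-y_1)\big)
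\]
satisfies $\Delta\psi=-2C_1\le-3$, and $\psi\ge|g|$ on $\partial B_{2R}$. By the
maximum principle, $|g(x)|\le\psi(x)\le6C_1x_1R=6C_1H(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corner}]
Let $R=\lceil m^{1-\nu/2}\rceil$. By Lemma~\ref{lem:outer}, there are integers
$K_\pm=-\kappa\log(m/R)+O(1)$ with $K_-H\le f_m\le K_+H$ on $\partial B_R$. From
\eqref{eq:above} and \eqref{eq:below} we get
\[
 K_-H+f_R\le f_m\le K_+H+f_R\qquad\text{on }B_R .
\]
Outside $B_R$, Lemma~\ref{lem:outer} gives $-f_m/H\le\kappa\log(m/R)+C$. Since
$b_R\ge0$, it follows that
\[
 a_R+\kappa\log(m/R)-C\le a_m\le b_m\le b_R+\kappa\log(m/R)+C .
\]
Iterating $m\mapsto R$ reaches a bounded value after $O(\log\log m)$ steps, and
the logarithms telescope.
\end{proof}

\section{A Self-Similar Potential}\label{sec:construction}

It remains to prove Proposition~\ref{prop:Phi}. We construct the graph of the
vector field $F(y)=\nabla\Phi(y)-y$ inside $\C^2$, where a point $(\zeta,Z)$
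stands for
\[
 y=(\Re\zeta,\Im\zeta),\qquad F=(\Im Z,\Re Z).
\]
In this section the letters $a,b,c,e,f,g,h$ denote vectors in $\C^2$.

\subsection{Triangles and Discs}

Let $\slope(X)=X_2/X_1$ and $\det(X,Y)=X_1Y_2-X_2Y_1$. If $\det(X,Y)\ne0$, then
\[
 D(X,Y)=\text{the closure of }\{\slope(X+sY):\Im s<0\}
\]
is a disc in the Riemann sphere. It does not change if we apply a real change of
basis of positive determinant to $(X,Y)$, or if we multiply both vectors by one
nonzero complex number. A matrix in $GL_2(\C)$ acts on these discs by the
corresponding M\"obius transformation. Write $\triangle(X,Y)$ for an oriented
triangle with consecutive edges $X$, $Y$, $-X-Y$, and call $D(X,Y)$ its disc. An
inequality $\det(X,Y)>0$ always includes the assertion that the determinant is
real.

\begin{lemma}\label{lem:graph}
The disc $D=D(X,Y)$ is bounded if and only if $\Im(\overline{X_1}Y_1)>0$. If it is
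bounded and $\det(X,Y)>0$, then $\triangle(X,Y)$ projects to a positively oriented
triangle in the $y$-plane, over which it is the graph of an affine map $F$ with
derivative $M(D)$.
\end{lemma}

\begin{proof}
The disc is bounded exactly when $Y_1\ne0$ and the pole $s=-X_1/Y_1$ has positive
imaginary part. This is the stated inequality, which also says that the projection
is positively oriented. In that case the real span of $X$ and $Y$ is a graph
$Z=\tau\zeta+\xi\overline\zeta$, and $\det(X,Y)=-2i\xi\Im(\overline{X_1}Y_1)$. So
$\xi=i\rho$ with $\rho>0$. The slopes $\tau+i\rho\overline\zeta/\zeta$ of the
vectors in the span form $\partial D$, so $D$ has center $\tau$ and radius $\rho$.
The imaginary and real parts of $Z=\tau\zeta+i\rho\overline\zeta$ now read
$F=M(D)y$.
\end{proof}

\subsection{Two Subdivision Rules}

The rules below are identities between oriented polygonal paths, in which opposite
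segments cancel.

Suppose that $a+b+c=0$ and $\det(ia,b)>0$. Let $\Hex(a,b,c)$ be a closed path with
consecutive edges
\[
 a,\quad ia,\quad b,\quad ib,\quad c,\quad ic .
\]
Its three \emph{sides} are the pairs of edges $(ia,b)$, $(ib,c)$, and $(ic,a)$,
which have equal determinants. Each side spans a real affine plane and has a disc.
We call $D(a,b)=D(b,c)=D(c,a)$ the \emph{enclosing disc} of the hexagon.

\begin{lemma}\label{lem:hex}
With suitable positions for the terms, and summing over the cyclic permutations of
$(a,b,c)$,
\[
 \Hex(a,b,c)=\sum_{\mathrm{cyc}}\Big[\partial\triangle\big(\tfrac23ia,\tfrac23b\big)
  +\Hex\big(\tfrac13a,\tfrac13(b+ia),\tfrac13(c-ia)\big)\Big].
\]
The three side discs of the parent are mutually tangent. Each triangle, and two
sides of each child hexagon, have the same plane and disc as a side of the parent.
The third side disc of a child is tangent to all three side discs of the parent.
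This disc and the enclosing disc of the child both lie in $D(a,b)$.
\end{lemma}

\begin{proof}
Cut off the triangle spanned by the last two thirds of $ia$ and the first two
thirds of $b$, and do the same on the other sides. The remaining path has edges
$\frac13a,\frac13ia,\frac23(b+ia)$ and their cyclic images. The displayed child has
edges
\[
 \tfrac13a,\quad\tfrac13ia,\quad\tfrac13(b+ia),\quad\tfrac13(ib-a),\quad
 \tfrac13(c-ia),\quad\tfrac13(a+ic).
\]
Place its first two edges on the equal edges of the remaining path. Its third and
sixth edges then cover halves of two cuts. Its fourth edge starts at the midpoint
of a cut, and it cancels the fifth edge $\frac13(a-ib)$ of the next child, which
ends there. This proves the identity and the claims about planes. The children are
hexagons in our sense, since $\det(ia,b+ia)=\det(ia,b)$.

The claims about discs are invariant under $GL_2(\C)$, so we may check them for
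$a=(0,1)$ and $b=(1,0)$. The side discs are then $\{\Re\tau\le0\}$, the disc with
diameter $[0,1]$, and $\{\Re\tau\ge1\}$. The enclosing disc is $\{\Im\tau\ge0\}$.
Passing to $(a,b+ia,c-ia)$ translates all slopes by $i$, and the claims follow.
\end{proof}

Next let $e,f\in\R^2$ be a positive multiple of a basis of $\Z^2$ with determinant
$1$, and put $g=f+ie$. Let $\Arc(e,f)$ be a path that starts in the plane
$(1+i)\R^2$ and has consecutive edges
\[
 (1+\theta)e,\quad g,\quad i\theta g,\quad-(1-\theta)f .
\]
These add up to $(1+i)(e+\theta f)$, so the path also ends in $(1+i)\R^2$. Write
$L_e=D(e,f+ie)$, which depends only on the direction of $e$. For
\[
 e^0=(0,-1),\qquad f^0=(1,0),
\]
it is the half-plane $L_{e^0}=\{\Im\tau\le-1\}$. Applying $SL_2(\Z)$ shows that if
$e_1\ne0$, then $L_e$ is the Ford disc of $\mathcal B$ that touches the real axis
from below at $\slope(e)$.

Put $\alpha=(\theta+\theta^2)/2$ and $\beta=\theta-\alpha>0$. The equation
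$2\theta^3+3\theta^2+\theta=2$ gives
\begin{equation}\label{eq:cubic}
\begin{gathered}
 \lambda=1+2\alpha,\qquad \lambda(1+\theta)=(1+\theta)+(1+\alpha),\qquad
 \lambda\theta=2\alpha+\theta^3,\\
 \lambda(1-\theta)=\theta^2(1-\theta)+(\alpha+\theta^3),\qquad
 \beta=\alpha-\theta^2=\theta^2(1+\theta)-(1-\theta).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:arc}
Let $h=e+f$, $g'=h+ie$, and $g''=f+ih$. With suitable positions for the terms,
\begin{align*}
 \Arc(\lambda e,\lambda f)={}&\Arc(e,h)+\Arc(\theta^2h,\theta^2f)
   +\Hex(\alpha g,i\alpha g'',-i\alpha g')\\
 &+\partial\triangle\big((1+\alpha)e,(1+\alpha)g\big)
  +\partial\triangle\big((\alpha+\theta^3)ig,-(\alpha+\theta^3)f\big)
  +\partial\triangle(\beta g'',-\beta h).
\end{align*}
The first child arc starts where the parent does, and the second starts where the
first ends. The triangles have positive determinants, and their discs are
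$L_e,L_f,L_h$. These are also the side discs of the hexagon. The first triangle,
the side of the hexagon with disc $L_e$, and the first two edges of $\Arc(e,h)$
all lie in the plane of the first two edges of the parent.
\end{lemma}

\begin{proof}
We use the relations
\[
 g'=g+e,\qquad ig''=ig-f,\qquad ig'=g''-h,\qquad g+ig''-ig'=0 .
\]
Cut the first two triangles from the parent, at the ends of its first and third
edges. By \eqref{eq:cubic}, the remaining path has edges
\[
 (1+\theta)e,\quad(1+\alpha)g',\quad\alpha g,\quad i\alpha g,\quad
 (\alpha+\theta^3)ig'',\quad-\theta^2(1-\theta)f .
\]
This path is the concatenation of three pieces:
\begin{itemize}
\item the first two edges $(1+\theta)e,\ g'$ of $\Arc(e,h)$;
\item the four consecutive edges $\alpha g',\ \alpha g,\ i\alpha g,\ i\alpha g''$
of the hexagon;
\item the last two edges $i\theta^3g'',\ -\theta^2(1-\theta)f$ of
$\Arc(\theta^2h,\theta^2f)$.
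\end{itemize}
The unused edges of the first arc, the second arc, and the hexagon are, in this
order,
\[
 i\theta g',\ -(1-\theta)h;\qquad\theta^2(1+\theta)h,\ \theta^2g'';\qquad
 -\alpha g'',\ -i\alpha g' .
\]
By \eqref{eq:cubic} their sum is $\beta(ig'+h-g'')=0$. So the two arcs meet, and
the unused edges form a closed path. After cancellation it has edges
$i\beta g',\beta h,-\beta g''$, so it equals
$-\partial\triangle(\beta g'',-\beta h)$. This proves the identity and the claim
about planes.

The pairs $(e,g)$, $(ig,-f)$, and $(g'',-h)$ all have determinant $\det(e,f)>0$.
Up to real changes of basis of determinant $1$, they are $(e,f+ie)$, $(f,-e+if)$,
and $(h,f+ih)$, which have discs $L_e,L_f,L_h$. The sides of the hexagon are
$\alpha(g',g)$, $\alpha(ig,ig'')$, and $-\alpha(g'',ig')$. By the relations above,
these have the same three discs and positive determinants.
\end{proof}

\subsection{Iterating the Rules}

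Start with $\Arc(e^0,f^0)$ at the origin. In each round, subdivide every current
arc and hexagon, and keep all triangles produced. Let $\Pi$ be the real span of
$e^0$ and $f^0+ie^0$, that is,
\[
 \Pi=\{\Im\zeta=0,\ \Im Z+\Re\zeta=0\}.
\]

\begin{lemma}\label{lem:iterate}
\begin{enumerate}
\item[(a)] Each triangle either lies in $\Pi$, or has positive determinant and a
disc in $\mathcal B$.
\item[(b)] Among the triangles that do not descend from the first child of the
initial arc, the discs in $\mathcal B$ all lie in one bounded set.
\item[(c)] After $j$ rounds there are $O(3^j)$ triangles, and the squared lengths
of the current arcs and hexagons add up to $O(0.96^j)$. The whole construction
stays in a bounded subset of $\C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In every arc we have $f_1>0$. We also have $e_1>0$, unless the arc is reached by
always taking the first child. In that case $L_e=L_{e^0}$, and the first two edges
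lie in $\Pi$.

For the basis $(e^0,f^0)$, the vectors $g,g',g''$ have slopes $-i$, $-1-i$,
$-(1+i)/2$. By Lemma~\ref{lem:graph}, the enclosing disc of the hexagon in
Lemma~\ref{lem:arc} is the bounded disc through these points, namely
$\{|\tau+\frac12+i|\le\frac12\}$. It lies in $\{\Im\tau<0\}\cap\{\Re\tau\le0\}$.
Now apply $SL_2(\Z)$. For every arc, the enclosing disc is a compact subset of the
lower half-plane. If $e_1>0$, it also lies in the disc with diameter
$[\slope(e),\slope(f)]$.

By Lemma~\ref{lem:hex} and induction, each new side disc of a descendant of this
hexagon lies in that enclosing disc, and its boundary is tangent to three mutually
tangent members of the packing. So it belongs to $\mathcal B$. The only other disc
that ever occurs is $L_{e^0}$, and it is always inherited together with the plane
$\Pi$. This proves (a). Part (b) follows because the second child of the initial
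arc, and all arcs descending from it, have $\slope(e),\slope(f)\in[-1,0]$.

For (c), each arc or hexagon has three children and produces three triangles. Give
$\Arc(e,f)$ the weight $(2\|e\|+\|f\|)^2$. By the triangle inequality, its two
child arcs together have at most $(\frac94+9\theta^4)/\lambda^2<0.95$ times its
weight. Its child hexagon has at most $C$ times its weight, where $\Hex(a,b,c)$ is
given the weight $S=\|a\|^2+\|b\|^2+\|c\|^2$. The three children of a hexagon have
total weight
\[
 \frac19\Big(5S+12\sum_{k=1}^2\Im(\overline{a_k}b_k)\Big)\le\frac{5+2\sqrt3}{9}\,S<0.95\,S .
\]
Here we used Weitzenb\"ock's inequality
$|a_k|^2+|b_k|^2+|c_k|^2\ge2\sqrt3\,\Im(\overline{a_k}b_k)$. So the total weight
after $j$ rounds is $O(0.96^j)$, and weights are comparable to squared lengths.
Finally, each child meets its parent and lengths decay geometrically, so
everything stays bounded.
\end{proof}

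\subsection{Proof of Proposition~\ref{prop:Phi}}

\begin{proof}
The map $X\mapsto X^*=i\overline X$ fixes $(1+i)\R^2$ pointwise. It exchanges
$y_1$ with $y_2$, and $F_1$ with $F_2$. Let $\mathcal T$ consist of all our
triangles, together with their mirror images taken with reversed orientation. Let
$\mathcal C$ be the closed path $\Arc(e^0,f^0)-\Arc(e^0,f^0)^*$. The vertices of
the initial arc are
\begin{equation}\label{eq:vertices}
 (0,0),\quad(0,-1-\theta),\quad(1,-1-\theta-i),\quad(1+i\theta,-1-i),\quad
 (\theta+i\theta,-1-i).
\end{equation}
So $\mathcal C$ projects to the counterclockwise boundary of the L-shaped region
$\Omega=(0,1)^2\setminus[\theta,1]^2$.

\smallskip\noindent\emph{A Stokes identity.}
After $j$ rounds, $\mathcal C$ is the sum of the boundaries of the triangles
produced so far and a family of closed paths. These paths are the current
hexagons, their reversed mirror images, and the current arcs closed up by their
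reversed mirror images. The integral of a smooth $1$-form around a closed path of
length $\ell$ in a bounded set is $O(\ell^2)$. By Lemma~\ref{lem:iterate}(c),
every smooth $1$-form $\omega$ on $\C^2$ therefore satisfies
\begin{equation}\label{eq:stokes}
 \sum_{T\in\mathcal T}\int_Td\omega=\int_{\mathcal C}\omega ,
\end{equation}
and the sum converges absolutely.

The triangles in $\Pi$ or $\Pi^*$ project into the axes. By Lemma~\ref{lem:graph},
all the others are positively oriented graphs of affine maps. Apply
\eqref{eq:stokes} to forms that involve only $y$. It shows that the indicator
functions of the projected triangles add up to $\mathbf 1_\Omega$ almost
everywhere. So the triangles define a bounded vector field $F$ almost everywhere
on $\Omega$. On each projected triangle, $DF$ is a constant symmetric matrix and
$I+DF$ is critical.

\smallskip\noindent\emph{Self-similarity.}
The linear map $\Lambda(\zeta,Z)=\lambda^{-1}(\zeta,Z-\zeta)$ sends $e^0$ to
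$e^0/\lambda$ and $f^0$ to $(e^0+f^0)/\lambda$. So it sends the initial arc to its
first child. It commutes with both rules and with the mirror map. Hence
\begin{equation}\label{eq:similar}
 F(y/\lambda)=\lambda^{-1}\big(F(y)-(y_2,y_1)\big)\qquad
 \text{for almost every }y\in\Omega .
\end{equation}
Every triangle is the image under some $\Lambda^j$ of a triangle covered by
Lemma~\ref{lem:iterate}(b), or of the mirror image of one. It then lies over
$\lambda^{-j}\overline\Omega$, and $\|DF\|\le C+j$ on it. Thus
$\|DF(y)\|\le C\log(4/|y|)$.

\smallskip\noindent\emph{Regularity.}
Apply \eqref{eq:stokes} to $\omega=\psi(y)F_k\,dy_l$, where
$\psi\in C_c^\infty(\Omega)$ and $F_k$ is read as a coordinate on $\C^2$. The
right side vanishes. The resulting identities say that the piecewise derivative
$DF$ is the distributional derivative of $F$. So $F$ extends to a locally
Lipschitz map on $\overline\Omega\setminus\{0\}$.

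\smallskip\noindent\emph{Boundary values.}
Consider a side of $\Omega$ parallel to the $y_l$-axis. Let $\ell(y,F)$ be an
affine function that vanishes on the part of $\mathcal C$, and on all triangles of
$\Pi\cup\Pi^*$, lying over the interior of that side. Apply \eqref{eq:stokes} to
$\omega=\psi\,\ell\,dy_l$, with $\psi(y)$ supported near an interior point of the
side. After integrating by parts on $\Omega$, we find that $\ell(y,F(y))=0$ along
the side. By \eqref{eq:vertices} and the equation of $\Pi$, this gives
\[
 F_1+y_1=0\ \text{ on the sides }y_2=0\text{ and }y_1=1,\qquad
 F=(-1,-1)\ \text{ on the side }y_2=\theta .
\]
The mirror statements hold on the other three sides. We may therefore extend $F$
continuously by $(-1,-1)$ on $[\theta,1]^2$.

\smallskip\noindent\emph{Conclusion.}
Since $F$ is bounded and $DF$ is symmetric, there is a Lipschitz function $\Phi$
on $[0,1]^2$ with $\Phi(0)=0$ and $\nabla\Phi=F+y$. Its tangential derivative
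vanishes on the axes, so $\Phi=0$ there. Its normal derivative vanishes on $y_1=1$
and on $y_2=1$. So even reflection in these two lines extends $\Phi$ to $[0,2]^2$
with a continuous gradient away from the corners. Criticality is preserved by
these reflections. Parts (a) and (d) are now proved, and (c) follows by
integrating \eqref{eq:similar}, because $\theta>\frac12$.

For (b), consider the central square and the reflected copies of the triangles
from the first $j$ rounds. They cover all but area $O(0.96^j)$. The points within
distance $2\delta$ of their edges have area $O(3^j\delta)$. Choosing $j$ with
$9^j\le1/\delta<9^{j+1}$ proves (b).
\end{proof}

\section{Extension to Higher Dimensions}\label{sec:high}

For $d\ge3$, Lemma~\ref{lem:green}(c) shows that $E/H$ is bounded and tends to $0$
away from the corner, uniformly in $m$. So the transience class is decided within
a bounded distance of a corner, and no circle packing is needed.

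For real $K\ge0$, let $f_{R,K}$ be the least admissible function on $B_R$ with
boundary values $\lceil KH\rceil$. It is nondecreasing in $K$. For $R\ge4$ define
\[
 K_R=\sup\{K\ge0: f_{R,K}\text{ takes a negative value}\}.
\]

\begin{lemma}
The sequence $K_R$ converges to a limit $K_*\in(0,\infty)$ and is nondecreasing.
\end{lemma}

\begin{proof}
Let $R'>R$. By rounding, $f_{R',K}\le\lceil KH\rceil$ everywhere, and in
particular on $\partial B_R$. So $f_{R',K}\le f_{R,K}$ on $B_R$, and
$K_{R'}\ge K_R$. The maximum principle and Lemma~\ref{lem:green}(c), applied in
$B_R$, give $f_{R,K}\ge(K-C)H$. So $K_R\le C$.

Finally, let $K=4^{-d}$, so that $\lceil KH\rceil\in\{0,1\}$ on $\partial B_4$.
With these boundary values, take the function that is $-1$ at $(1,1,\dots,1)$ and
$(2,1,\dots,1)$ and is $0$ on the rest of $B_4$. Its Laplacian is $2d-1$ at these
two points and at most $d$ elsewhere. So it is admissible, and $K_4\ge4^{-d}$.
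\end{proof}

We prove Theorem~\ref{thm:high} with $c_d=K_*/\gamma_d$.

\subsection{Upper Bounding the Transience Class}

Fix $K>K'>K_*$. Suppose that for infinitely many $n$, some $\eta$ with at least
$Km^{3d-2}/\gamma_d$ grains has a transient stabilization. Take $f$ from
Lemma~\ref{lem:transient}, with $f(w)<0$ and, by symmetry, $|w|\le m/2$. By
\eqref{eq:linear} and Lemma~\ref{lem:green}(b,c), we have
$cK<C\log(2|w|)/|w|$. So $|w|$ is bounded independently of $n$.

Fix $R$ larger than this bound, and so large that $(2d-1)E\le\frac12(K-K')H$ on
$\partial B_R$. For large $n$, \eqref{eq:linear} and Lemma~\ref{lem:green}(a) give
$f\ge K'H$ on $\partial B_R$. Since $f$ is integer-valued and admissible,
$f\ge f_{R,K'}\ge0$ on $B_R$. This contradicts $f(w)<0$. Hence
$\limsup\tcl(\Cube)/n^{3d-2}\le K_*/\gamma_d$.

\subsection{Lower Bounding the Transience Class}

Fix $R$ and $0<K<K_R$. Place
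$N=\lfloor Km^{3d-2}/(\gamma_d+C\sqrt{R/m})\rfloor$ grains on $v$. By
Lemma~\ref{lem:green}(a), $\lceil NG(v,\cdot)\rceil\le\lceil KH\rceil$ on
$\partial B_R$. As in Section~\ref{sec:lower}, we glue $f_{R,K}$ into
$\lceil NG(v,\cdot)\rceil$. The result takes a negative value, so
$\tcl(\Cube)\ge N$. Letting $n\to\infty$, then $K\to K_R$, and then $R\to\infty$
completes the proof of Theorem~\ref{thm:high}. \qed

\appendix
\section{Appendix for Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
The heat kernel of the path $\{1,\dots,n\}$, killed at $0$ and $m$, is
\[
 p_t(i,j)=\frac2m\sum_{k=1}^ne^{-\mu_kt}\sin\frac{\pi ki}m\sin\frac{\pi kj}m,\qquad
 \mu_k=4\sin^2\frac{\pi k}{2m},
\]
and $4k^2\le m^2\mu_k\le\pi^2k^2$. We have
$G(x,w)=\int_0^\infty\prod_lp_t(x_l,w_l)\,dt$. Put $s_j=\sin(\pi j/m)$ and
$U_k(j)=\sin(\pi kj/m)/s_j$, and define
\[
 Q_t(i,j)=\frac{m\,p_{m^2t}(i,j)}{s_is_j}=2\sum_{k=1}^ne^{-m^2\mu_kt}U_k(i)U_k(j)\ge0 .
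\]
Then
\begin{equation}\label{eq:product}
 G(x,w)=m^{2-d}\prod_{l=1}^ds_{x_l}s_{w_l}\int_0^\infty\prod_{l=1}^dQ_t(x_l,w_l)\,dt .
\end{equation}

\smallskip\noindent\emph{Monotonicity.}
The function $r(i)=p_t(1,i)/s_i$ satisfies
\[
 \dot r(i)=\frac{s_{i+1}}{s_i}\big(r(i+1)-r(i)\big)
 +\frac{s_{i-1}}{s_i}\big(r(i-1)-r(i)\big)-\mu_1r(i),
\]
where $s_0=s_m=0$. So the differences $r(i)-r(i+1)$, for $1\le i<n$, solve a
linear system with nonnegative off-diagonal coefficients and nonnegative initial
values. Hence $Q_t(1,\cdot)$ is nonincreasing, and by symmetry $Q_t(n,\cdot)$ is
nondecreasing. Since $\sum_iQ_t(n,i)s_i^2=me^{-m^2\mu_1t}$ and
$\sum_{i\ge m/2}s_i^2\ge m/4$, we get
\begin{equation}\label{eq:dominate}
 Q_t(n,j)\le4e^{-4t}\qquad\text{for }j\le m/2 .
\end{equation}

\smallskip\noindent\emph{Part (a).}
Note that $\eps\ge1/m$. From $U_k(j)=\sum_{l=0}^{k-1}\cos((k-1-2l)\pi j/m)$ we get
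$|U_k|\le k$, and $|U_k(j)-k|\le Ck^2\eps$ for $j\le\eps m$. Also
$U_k(n)=(-1)^{k-1}U_k(1)$ and $\pi^2k^2-m^2\mu_k\le Ck^3/m$. Let
\[
 \vartheta(t)=2\sum_{k\ge1}(-1)^{k-1}k^2e^{-\pi^2k^2t},\qquad
 \gamma_d=\pi^{2d}\int_0^\infty\vartheta(t)^d\,dt .
\]
Comparing the series term by term gives, for all $i$ and all $j\le\eps m$,
\[
 |Q_t(i,j)-Q_t(i,1)|+|Q_t(n,1)-\vartheta(t)|
 \le C\eps\sum_{k\ge1}(k^3+k^5t)e^{-4k^2t}\le C\eps t^{-2}e^{-2t}.
\]
Letting $m\to\infty$ in \eqref{eq:dominate} shows that
$0\le\vartheta(t)\le4e^{-4t}$. As $\vartheta$ is positive for large $t$, we have
$0<\gamma_d<\infty$. Put $\delta(t)=C\min\{1,\eps t^{-2}\}e^{-2t}$. Using
$Q_t(i,1)\ge Q_t(n,1)$ for the first inequality and \eqref{eq:dominate} for the
second, we obtain
\[
 \prod_lQ_t(x_l,w_l)\ge\vartheta(t)^d-\delta(t),\qquad
 \prod_lQ_t(n,w_l)\le\vartheta(t)^d+\delta(t).
\]
We have $\int_0^\infty\delta(t)\,dt=O(\sqrt\eps)$. Moreover $s_{x_l}\ge s_1=s_n$,
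and $s_j=(1+O(\eps^2))\pi j/m$ for $j\le\eps m$. Now (a) follows from
\eqref{eq:product}.

\smallskip\noindent\emph{Part (b).}
For $t\ge1$ the term $k=1$ dominates $Q_t$, because
$\sum_{k\ge2}k^2e^{\pi^2-4k^2}<\frac12$. So $Q_t\ge e^{-\pi^2t}$ for $t\ge1$.
Insert this in \eqref{eq:product}, together with $s_{x_l}\ge2/m$ and
$s_{w_l}\ge2w_l/m$.

\smallskip\noindent\emph{Part (c).}
Let $P_t(j)=\sum_ip_t(j,i)\le1$, so that $E(x)=\int_0^\infty\prod_lP_t(x_l)\,dt$.
Since $|\sum_i\sin(\pi ki/m)|\le2m/(\pi k)$,
\[
 P_t(j)\le\frac{4j}m\sum_{k\ge1}e^{-4k^2t/m^2}\le Cj\,t^{-1/2}e^{-2t/m^2}.
\]
Assume that $x_d=|x|$. For $d=2$ we get
\[
 E(x)\le C\int_0^{|x|^2}x_1t^{-1/2}\,dt
 +C\int_{|x|^2}^\infty x_1x_2\,t^{-1}e^{-4t/m^2}\,dt\le CH(x)\log(2m/|x|).
\]
For $d\ge3$, the first $d-1$ factors have product at most
$Cx_1\cdots x_{d-1}\min\{1,1/t\}$. So
\[
 E(x)\le C\frac{H(x)}{|x|}\int_0^\infty\min\{1,1/t\}\min\{1,|x|t^{-1/2}\}\,dt
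 \le CH(x)\frac{\log(2|x|)}{|x|}.
\]

\smallskip\noindent\emph{Part (d).}
Expanding in sines in only one coordinate gives
\[
 G(v,(1,1))=\frac2m\sum_{k=1}^n(-1)^{k-1}s_k^2\,\frac{\sinh\xi_k}{\sinh m\xi_k},
 \qquad\text{where }\sinh\frac{\xi_k}2=\sin\frac{\pi k}{2m}.
\]
Here $ck\le m\xi_k\le\pi k$, and $m\xi_k\to\pi k$ for fixed $k$. By (a) and
dominated convergence,
\[
 \gamma_2=\lim_{m\to\infty}m^4G(v,(1,1))
 =2\pi^3\sum_{k\ge1}\frac{(-1)^{k-1}k^3}{\sinh\pi k}.
\]
The Jacobi function $\operatorname{sn}$ of modulus $1/\sqrt2$ has nome $e^{-\pi}$
and quarter period $\mathbf K=\Gamma(1/4)^2/(4\sqrt\pi)$. The Fourier series of
its square~\cite[\S22.11]{DLMF} is
\[
 \frac{\mathbf K^2}2\operatorname{sn}^2\Big(\frac{2\mathbf Ku}\pi\Big)
 =\text{const}-\pi^2\sum_{k\ge1}\frac{k\cos2ku}{\sinh\pi k}.
\]
Differentiate twice at $u=\pi/2$ and use $(\operatorname{sn}^2)''(\mathbf K)=-1$.
This gives $\sum_k(-1)^{k-1}k^3/\sinh\pi k=\mathbf K^4/(2\pi^4)$. Hence
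$\gamma_2=\mathbf K^4/\pi=\Gamma(1/4)^8/(256\pi^3)$.
\end{proof}

\begin{thebibliography}{HLM+08}
\bibitem[BG07]{BG} L.~Babai and I.~Gorodezky. Sandpile transience on the grid is
polynomially bounded. In \emph{Proc.\ SODA}, 2007.
\bibitem[BTW87]{BTW} P.~Bak, C.~Tang, and K.~Wiesenfeld. Self-organized
criticality: an explanation of the $1/f$ noise. \emph{Phys.\ Rev.\ Lett.}, 59, 1987.
\bibitem[CV12]{CV} A.~Choure and S.~Vishwanathan. Random walks, electric networks
and the transience class problem of sandpiles. In \emph{Proc.\ SODA}, 2012.
arXiv:1105.3368.
\bibitem[DFGX17]{DFGX} D.~Durfee, M.~Fahrbach, Y.~Gao, and T.~Xiao. Nearly tight
bounds for sandpile transience on the grid. arXiv:1704.04830, 2017.
\bibitem[Dha90]{Dhar} D.~Dhar. Self-organized critical state of sandpile automaton
models. \emph{Phys.\ Rev.\ Lett.}, 64, 1990.
\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}.
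\url{https://dlmf.nist.gov}.
\bibitem[FLP10]{FLP} A.~Fey, L.~Levine, and Y.~Peres. Growth rates and explosions
in sandpiles. \emph{J.\ Stat.\ Phys.}, 138, 2010.
\bibitem[HLM+08]{HLMPPW} A.~Holroyd, L.~Levine, K.~M\'esz\'aros, Y.~Peres,
J.~Propp, and D.~Wilson. Chip-firing and rotor-routing on directed graphs. In
\emph{In and Out of Equilibrium 2}. Birkh\"auser, 2008.
\bibitem[Kai26]{Kaiser} R.~Kaiser. On the central square of constant height of the
identity sandpile in square boxes with wired boundary conditions.
arXiv:2612.11003, 2026.
\bibitem[LPS16]{LPS16} L.~Levine, W.~Pegden, and C.~K. Smart. Apollonian structure
in the Abelian sandpile. \emph{Geom.\ Funct.\ Anal.}, 26, 2016.
\bibitem[LPS17]{LPS17} L.~Levine, W.~Pegden, and C.~K. Smart. The Apollonian
structure of integer superharmonic matrices. \emph{Ann.\ of Math.}, 186, 2017.
Statement quoted from arXiv:1309.3267.
\bibitem[PS13]{PS13} W.~Pegden and C.~K. Smart. Convergence of the Abelian
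sandpile. \emph{Duke Math.\ J.}, 162, 2013.
\bibitem[PS20]{PS20} W.~Pegden and C.~K. Smart. Stability of patterns in the
Abelian sandpile. \emph{Ann.\ Henri Poincar\'e}, 21, 2020. arXiv:1708.09432.
\bibitem[Spo15]{Spo} A.~Sportiello. The limit shape of the Abelian sandpile
identity. Announcement, 2015, as reported in \cite{PS20,Kaiser}.
\end{thebibliography}

\end{document}
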